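# Counting robust limit cycles: Smale's bound outside an exponentially small set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normalized planar polynomial vector field of degree $d$ has at most $d^2\log^\kappa(d/\varepsilon)$ limit cycles in the unit square that are hyperbolic with constant $\varepsilon$. Here $\kappa$ is an absolute constant, and the exponent of $d$ is sharp. We deduce that a polynomial bound, as requested in Smale's thirteenth problem, holds for the total number of limit cycles in the plane outside an exponentially small set of coefficients. For the Kostlan–Shub–Smale ensemble, the probability of having more than $d\,t^\kappa$ limit cycles is at most $e^{-t}$ for $t\ge\log(10d)$. We prove corresponding tail bounds for the real Fubini–Study ensemble, for small random perturbations of an arbitrary field, and for random Liénard systems.

## 1. Introduction

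In the second part of his sixteenth problem, Hilbert asked how many limit cycles a planar polynomial vector field $F$ of degree $d$ can have. Let $N(F)$ be this number and $H(d)$ its supremum. Smale [Sm] asked whether $H(d)$ is bounded by a fixed power of $d$.

The finiteness of each $N(F)$ is due to Écalle and Ilyashenko (see the survey [Il]). A recent preprint [OA] presents a proof that $H(d)<\infty$, with no effective bound. We use neither result. The lower bound of order $d^2\log d$ in [CL] has lately been raised to $d^{2.22}$ [LQS] and then to $d^4$ [L2].

The explicit upper bounds closest to this paper concern restricted versions of the problem, which allow dependence on nondegeneracy parameters. For quadratic fields, Ilyashenko and Llibre [IL] obtained a bound that is doubly exponential in a power of the inverse distance from the cycles to the singular points. For Liénard systems of odd degree with bounded coefficients, Ilyashenko and Panov [IP] obtained a bound that is triply exponential in the degree.

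Brudnyi [Br] began the probabilistic study of the problem, and it was continued in [L1, KLN]. Apart from the count of innermost cycles, the upper bounds in those works concern small perturbations of a center. Lundberg [L1] asked for non-perturbative bounds on the mean, in particular for the Kostlan–Shub–Smale ensemble and for Liénard systems. We consider the stronger question that connects his problems with Smale's.

**Problem 1.1.** How large is the set of fields of degree $d$ having more than a given number of limit cycles, and how robust can those cycles be?

Throughout, $C$, $c$, $O(1)$ and $\kappa$ denote positive absolute constants. The exponent $\kappa$ is effective, but we make no attempt to optimize it.

### 1.1. Robust limit cycles

Where a planar field $X$ does not vanish, put
$$\phi=\arg X,\qquad \mathbf n=(-\sin\phi,\cos\phi),\qquad a=\mathbf n\cdot\nabla\phi=\operatorname{div}(X/|X|).$$
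Parametrize a closed orbit $\gamma$ by arclength $s\in\mathbb R$ in the direction of the flow. Between $\gamma(s)$ and $\gamma(s')$, the linearized flow multiplies normal displacements by $J(s,s')=\exp\int_s^{s'}a$.

**Definition.** A closed orbit $\gamma$ is *$\varepsilon$-attracting* if $|X|\ge\varepsilon$ on $\gamma$ and
$$J(s,s')\le\varepsilon^{-1}e^{-\varepsilon(s'-s)}\qquad\text{for all }s\le s'.$$
It is *$\varepsilon$-hyperbolic* if it is $\varepsilon$-attracting for $X$ or for $-X$.

Every hyperbolic limit cycle is $\varepsilon$-hyperbolic for some $\varepsilon>0$. Our main result is deterministic.

**Theorem 1.2 (polylogarithmic bound).** *Let $R\ge1$ and $0<\varepsilon\le1/10$. Let $X$ be a real vector field that is holomorphic, with $|X|\le1$, at all points of $\mathbb C^2$ within distance $1$ of $[-R,R]^2$. Then $X$ has at most*
$$R^2\log^\kappa(R/\varepsilon)$$
*$\varepsilon$-hyperbolic limit cycles in $[-R,R]^2$.*

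**Corollary 1.3 (restricted Hilbert problem in every degree).** *Let $F$ have degree at most $d$, with $|F|\le1$ on $[-2,2]^2$, and let $0<\varepsilon\le1/10$. Then $F$ has at most $d^2\log^\kappa(d/\varepsilon)$ $\varepsilon$-hyperbolic limit cycles in $[-1,1]^2$.*

**Remark 1.** Both bounds are sharp up to the value of $\kappa$. A doubly periodic field with a hyperbolic cycle shows that $R^2$ is needed. Chebyshev pullbacks of a fixed field (see [EKM]) give $cd^2$ cycles with $\varepsilon=d^{-O(1)}$. Finally, $\dot z=iz+e^{-Cm}z\sin(m|z|^2)$ has $cm$ cycles in the unit disk with $\log(1/\varepsilon)=O(m)$.

### 1.2. Tail bounds for the total number of limit cycles

Let $F^h(\xi)=\xi_0^dF(\xi_1/\xi_0,\xi_2/\xi_0)$ and $\|F\|_\infty=\max_{S^2}|F^h|$. Writing $F^h=\sum_{|\alpha|=d}c_\alpha\binom d\alpha^{1/2}\xi^\alpha$, define
$$\|F\|_K^2=\sum|c_\alpha|^2,\qquad \|F\|_{FS}^2=\binom{d+2}2\frac1{4\pi}\int_{S^2}|F^h|^2.$$
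Both norms dominate $\|F\|_\infty$. Their standard Gaussian measures are the *Kostlan–Shub–Smale* (or Kostlan) ensemble and the *real Fubini–Study* ensemble.

**Theorem 1.4 (stretched exponential tails).** *Let $d\ge1$ and $t\ge\log(10d)$, and let $F_0$ be a fixed field of degree at most $d$.*

1. *If $G$ is a Kostlan field of degree $d$ and $\|F_0\|_K\le e^t$, then*
$$\mathbb P\{N(F_0+G)>d\,t^\kappa\}\le e^{-t}.$$
2. *If $G$ is a real Fubini–Study field of degree $d$ and $\|F_0\|_{FS}\le e^t$, then*
$$\mathbb P\{N(F_0+G)>d^2t^\kappa\}\le e^{-t}.$$

Here all limit cycles in the plane are counted. For the Kostlan ensemble, integrating the tail gives
$$cd\le(\mathbb EN^k)^{1/k}\le Cd\,(k+\log d)^\kappa\qquad(k\ge1),$$
where the lower bound is from [L1]. For the real Fubini–Study ensemble, Lundberg asked whether the mean grows faster than $d^2$. It can do so by at most a power of $\log d$. Since $F_0$ may be much larger than $G$, the theorem is also a smoothed analysis in the sense of [ST].

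**Corollary 1.5 (many limit cycles are rare and fragile).**

1. *If the monomial coefficients of $F$ are independent and uniform in $[-1,1]$, then $\mathbb P\{N(F)>t^\kappa\}\le e^{-t}$ for all $t\ge10d$.*
2. *For every $F$ of degree at most $d$ and every $0<\varepsilon\le1/10$, some $\tilde F$ of degree at most $d$ satisfies*
$$\|\tilde F-F\|_\infty\le\varepsilon\|F\|_\infty,\qquad N(\tilde F)\le d^2\log^\kappa(d/\varepsilon).$$

Thus, for any fixed $A$, a bound of Smale's form holds outside a set of relative volume $e^{-d^A}$. Moreover, any field with $cd^4$ limit cycles, such as those of [L2], loses nearly all of them under some perturbation of relative size $e^{-d^c}$. Our results do not bound $H(d)$ itself.

### 1.3. Random Liénard systems

Smale singled out the fields
$$F(x,y)=(y-f(x),\,-x),\qquad f(x)=\sum_{j=1}^df_jx^j,\quad d\ge3\text{ odd}.\tag{1.1}$$

**Theorem 1.6 (Liénard systems).** *Let $B\ge1$. Suppose the $f_j$ are independent, have densities bounded by $B$, and satisfy $\mathbb E|f_j|\le B$. Then*
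$$\mathbb P\{N(F)>(dt)^\kappa\}\le e^{-t}\qquad\text{for all }t\ge\log(10dB).$$

In particular, $\mathbb EN\le d^{O(1)}$ for Gaussian coefficients with Kac, Kostlan or Weyl weights. This answers the problem in [L1, §6.3].

### Outline of the paper

Section 2 collects preliminaries. In Section 3 we prove Theorem 1.2 and Corollary 1.3. The main step cuts each unit square into polylogarithmically many regions. In each region relevant to the count, a single Taylor polynomial follows an orbit for as long as the orbit stays there. This replaces the Poincaré map by a composition of algebraic functions of low degree.

In Sections 4 and 5 we show that, with high probability and in suitable coordinates, every limit cycle is $\varepsilon$-hyperbolic. This yields the remaining results. Section 6 lists open problems.

Several ingredients have earlier sources. Subdivision according to the sizes of derivatives appears in Bombieri and Pila [BP]. Covering an algebraic function by logarithmically many analytic charts is due to Yomdin [Y]. Summing distortion over disjoint intervals is the Denjoy–Schwartz argument [Sc]. The final count of zeros follows the growth-and-zeros method used in [IP, IL]. Rotated families are due to Duff [Du]. Kaloshin and Hunt [KH] counted periodic points of typical maps by first proving quantitative hyperbolicity.

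## 2. Preliminaries

We use freely two standard facts: a closed orbit surrounds an equilibrium, and it meets an arc transverse to the field at most once.

### 2.1. Semialgebraic functions

A semialgebraic set has *complexity* at most $D$ if it is described by sign conditions on at most $D$ polynomials of degree at most $D$. We take $D\ge2$. The complexity of a function is that of its graph.

We use the following consequences of cylindrical decomposition [BPR, Chs. 5, 11, 14]. A first-order formula in boundedly many variables, built from sets of complexity $D$, defines a set of complexity $D^{O(1)}$. A planar set of complexity $D$ and dimension at most one is a disjoint union of $D^{O(1)}$ points, vertical segments and graphs of analytic functions, each of complexity $D^{O(1)}$.

**Lemma 2.1.** *Let $g$ be a real function of complexity $D$, defined on a subset of $\mathbb R$. There are $K=D^{O(1)}\ge1$ and a nonempty set $\Sigma\subset\mathbb C$ of at most $K$ points with the following property. Suppose $x$ is in the domain of $g$ and $\rho=\operatorname{dist}(x,\Sigma)>0$. Then $g$ is defined on $(x-\rho,x+\rho)$ and extends holomorphically to the disk with this diameter. The extension is constant, or satisfies $|g''/g'|\le K/\rho$ on the concentric disk of radius $\rho/2$.*

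*Proof.* Split the domain into $D^{O(1)}$ points and open intervals such that, on each interval, $g$ is analytic and $\Phi(x,g(x))=0$ for an irreducible $\Phi\in\mathbb C[x,y]$ of degree at most $D$. Put the points and the endpoints of the intervals in $\Sigma$.

If $\Phi_x\equiv0$, then $g$ is constant on the interval. Otherwise add to $\Sigma$ the zeros of the leading coefficient and discriminant of $\Phi$ in $y$, and the zeros of $\operatorname{Res}_y(\Phi,\Phi_x)$. Then $g$ continues to the disk, and $g'\ne0$ there.

Suppose $g'$ is nonconstant. Bézout's theorem for $\Phi=\Phi_x+\lambda\Phi_y=0$ shows that $g'$ takes each value $\lambda$ at most $D^2$ times. Hence the image of $\log g'$ contains no disk of radius greater than $\pi D^2$. Bloch's theorem gives $|(\log g')'|\le CD^2/\rho$ on the smaller disk. ∎

### 2.2. Rotated families

Let $F_\lambda$ be a smooth family of planar fields, indexed by an open interval, and put $\chi=\partial_\lambda\arg F_\lambda$. Call the family *rotated* if $F_\lambda\wedge F_{\lambda'}\ge0$ whenever $\lambda<\lambda'$, and neither this function nor $\chi$ vanishes identically on a closed orbit of $F_\lambda$.

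A hyperbolic cycle $\gamma$ moves smoothly with $\lambda$. By the variational equation, its normal velocity $v$ is the periodic solution of
$$dv/ds=av+\chi.\tag{2.1}$$
Reversing time leaves $|v|$ unchanged. If $\gamma$ is attracting, then
$$v(s)=\int_{-\infty}^sJ(u,s)\chi(u)\,du>0,\qquad J(s,s')=\frac{v(s')}{v(s)}\exp\Big(-\int_s^{s'}\frac\chi v\Big).\tag{2.2}$$

**Lemma 2.2.** *In a rotated family, all closed orbits of $F_\lambda$ are hyperbolic for almost every $\lambda$. For every Borel function $\psi\ge0$,*
$$\int\sum_{\gamma\text{ cycle of }F_\lambda}\int_\gamma\psi\,|v|\,ds\,d\lambda\le\int_{\mathbb R^2}\psi.$$

*Proof.* Let $\gamma$ be a closed orbit of length $\ell$, and let $\Pi(x,\lambda)$ be the return map of a normal segment. At $\gamma$ we have $\partial_\lambda\Pi=\int_0^\ell J(s,\ell)\chi\,ds>0$. The nearby closed orbits therefore form a graph $\lambda=\lambda(x)$, whose critical points are exactly the nonhyperbolic ones. Countably many such graphs account for all closed orbits, so Sard's theorem gives the first claim.

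Closed orbits for different parameters are disjoint [Du]. Indeed, if $\gamma$ belongs to $F_\lambda$, its closed interior is invariant under $F_{\lambda'}$ in one time direction, and its closed exterior is invariant in the other. A closed orbit of $F_{\lambda'}$ meeting $\gamma$ would lie in both sets and so equal $\gamma$, which the definition excludes.

Thus $(s,\lambda)\mapsto\gamma_\lambda(s)$ is injective on the union of all hyperbolic cycles. Its Jacobian has modulus $|v|$, and a change of variables finishes the proof. ∎

### 2.3. Sinks and sources

**Lemma 2.3.** *Let $M$ be sufficiently large. Suppose $|X(z)-Az|\le M|z|^2$ for $|z|\le1/M$, where $\|A\|\le M$, $\det A\ge1/M$ and $|\operatorname{tr}A|\ge1/M$. Then $|z|\ge M^{-11}$ on every closed orbit.*

*Proof.* The function $W=|Az|^2+(\det A)|z|^2$ lies between $|z|^2/M$ and $2M^2|z|^2$. By Cayley–Hamilton,
$$\dot W=2(\operatorname{tr}A)|Az|^2+O(M^3|z|^3).$$
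Since $|Az|\ge|z|/M^2$, this is nonzero for $0<|z|\le M^{-9}$. The minimum of $W$ on a closed orbit is therefore at least $M^{-19}$, which gives the claim. ∎

## 3. Robust limit cycles: Proofs of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* After a dilation by a constant factor, we may assume that $R$ is an integer and that the hypothesis on $X$ holds within distance $100$ of the square. Decreasing $\varepsilon$, we may assume that $\varepsilon\le1/R$ and that $\varepsilon$ is smaller than any required absolute constant. Put
$$L=\log(1/\varepsilon),\qquad\delta=\varepsilon^9,\qquad r=\varepsilon^{11},\qquad\eta=\varepsilon^{100}.$$
By time reversal, it suffices to prove that $|\mathcal C|\le R^2L^{O(1)}$ for any finite family $\mathcal C$ of $\varepsilon$-attracting cycles in the square.

**Step 1. Neighborhoods of cycles.** Consider a $C^1$ arc on which $X\ne0$. Call it *tangential* if its tangent line everywhere makes an angle at most $2\delta$ with $X$. Call it *transverse* if this angle is everywhere at least $\delta/2$.

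**Lemma 3.1.**

1. *Distinct cycles of $\mathcal C$ are more than $\delta$ apart.*
2. *A tangential arc meets at most one cycle of $\mathcal C$.*
3. *Let $S$ be a transverse arc whose first return map $\Pi$ is an increasing homeomorphism of $S$, with continuous return time. Let $p_0\in S$ lie on a cycle of $\mathcal C$, and let $p\in S$ be at arclength $r$ from $p_0$. Then $\Pi$ moves $p$ toward $p_0$ by arclength at least $2\varepsilon^{27}$.*

*Proof.* Fix $\gamma\in\mathcal C$. Within distance $c\varepsilon$ of $\gamma$ we have $|\nabla\phi|\le C/\varepsilon$ and $|\nabla^2\phi|\le C/\varepsilon^2$. In particular, $\gamma$ has length $\ell\ge c\varepsilon$. The periodic function $v(s)=\int_{-\infty}^sJ(u,s)\,du$ satisfies $v'=av+1$ and $c\varepsilon\le v\le\varepsilon^{-2}$.

The map $(s,u)\mapsto\gamma(s)+u\mathbf n(s)$ is a local diffeomorphism for $|u|\le c\varepsilon$, and we lift curves through it. A tangential arc, oriented along $X$, satisfies
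$$du/ds=au+O(\varepsilon^{-2}u^2+\delta).$$
For $\zeta=u/v$ this becomes
$$\frac{d\zeta}{ds}=-\frac1v\big(\zeta+O(\varepsilon^{-6}\zeta^2+\delta)\big).$$
So such an arc cannot leave the tube $|\zeta|\le\varepsilon^7$. For orbits the term $\delta$ is absent, and in the tube
$$(\log|\zeta|)'\le-\varepsilon^2/2.\tag{3.1}$$
The image of the tube thus lies in the basin of $\gamma$. It contains the $c\varepsilon^8$-neighborhood of $\gamma$, which proves (1). For (2), start the arc at the earlier of two supposed intersections.

For (3), take $p_0=\gamma(0)$ and lift the subarc $[p_0,p]$ starting at $(0,0)$. Along it $|s|\le2r$, and the directions of $X$ and $\mathbf n(s)$ vary by $O(r/\varepsilon)\ll\delta$. Hence $|u(p)|\ge c\delta r$ and $|\zeta(p)|\ge c\varepsilon^{22}$.

The subarc lies in the basin of $\gamma$, so $\Pi$ maps it into itself. By continuity starting from $p_0$, the lifted return orbits end on the lift of the subarc through $(\ell,0)$. Thus $s$ increases by at least $\ell-4r\ge c\varepsilon$. By (3.1), the values of $\zeta$ at $p$ and $\Pi(p)$ differ by at least $c\varepsilon^{25}$. Since $|\nabla\zeta|\le C/\varepsilon$ in the tube, (3) follows. ∎

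**Step 2. A partition adapted to the flow.** Put $k=\lceil L\rceil$, $\sigma=\varepsilon^{2k}$, and
$$b_{ij}=(X\cdot\nabla)^jz_i\qquad(i=1,2;\ 1\le j\le k).$$
Along an orbit, $b_{ij}$ is the $j$th time derivative of the coordinate $z_i$. From any complex point within distance $50$ of the square, the complex flow exists for $|t|\le1$ and moves the point by at most $1$. Hence $|b_{ij}|\le j!$ there.

On each unit lattice square $Q$, Taylor expansion gives real polynomials $\tilde b_{ij}$ of degree $O(L^2)$ with $|\tilde b_{ij}-b_{ij}|\le\sigma$ on $Q$. We may take them to be nonconstant. Define
$$\Gamma_Q=\partial Q\cup\bigcup_{i,j}\ \bigcup_{l=0}^\infty\{z\in Q:|\tilde b_{ij}(z)|=2^l\sigma\}.$$
Only $O(L^2)$ values of $l$ contribute, so $\Gamma_Q$ is a one-dimensional set of complexity $L^{O(1)}$.

A *face* is the closure of a component of $Q\setminus\Gamma_Q$. On a face, each $\tilde b_{ij}$ stays in $[-\sigma,\sigma]$ or in a single interval $\pm[2^l\sigma,2^{l+1}\sigma]$. On any compact subset of a face we therefore have
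$$\operatorname{osc}b_{ij}\le\min|b_{ij}|+4\sigma.\tag{3.2}$$

Since $b_{i1}=X_i$, this has two consequences. First, if $|X_i|\ge\varepsilon/5$ somewhere in a face, then $X_i$ has constant nonzero sign on that face. Second, a face meeting a cycle of $\mathcal C$ is *fast*, meaning that for some $i$ we have $|X_i|\ge\varepsilon/4$ throughout the face.

Let $\Psi_Q(z,t)$ be the polynomial map with components $z_i+\sum_{1\le j<k}\tilde b_{ij}(z)t^j/j!$.

**Lemma 3.2.** *If an orbit segment $z(t)$, $0\le t\le\tau$, lies in a fast face of $Q$, then $\tau\le4/\varepsilon$ and*
$$|z(t)-\Psi_Q(z(0),t)|\le\eta\qquad(0\le t\le\tau).$$

*Proof.* One coordinate is monotone with speed at least $\varepsilon/4$, which bounds $\tau$. It follows that $4\sigma\sum_{j=1}^k\tau^j\le\eta/10$.

Fix $i$. Let $\omega_j$ be the oscillation of $z_i^{(j)}$ on $[0,\tau]$, and let $\mu_j$ be the minimum of its modulus. The mean value theorem gives $\mu_j\tau\le\omega_{j-1}$, and (3.2) gives $\omega_j\le\mu_j+4\sigma$. Hence
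$$\omega_j\tau^j\le\omega_{j-1}\tau^{j-1}+4\sigma\tau^j.$$
As $\omega_0\le1$, we get $\omega_j\tau^j\le2$ for all $j\le k$, and then
$$\tau^k\max|z_i^{(k)}|\le(\mu_k+\omega_k)\tau^k\le4.$$
The Taylor remainder is at most $4/k!$. This is less than $\eta/10$ for small $\varepsilon$, because $k!\ge(L/e)^L$. Replacing $b_{ij}$ by $\tilde b_{ij}$ adds an error of at most $\eta/10$. ∎

Now partition $\Gamma=\bigcup_Q\Gamma_Q$ into vertices and open edges, with $L^{O(1)}$ of them in each square, so that each $\Gamma_Q$ is a union of these pieces. By Section 2.1 we can arrange the following for every edge.

- It has complexity $L^{O(1)}$, and its endpoints are vertices.
- It is an analytic graph $x\mapsto e(x)$, of slope at most $1$ in modulus, over an interval of one of the coordinate axes.
- The signs of $|Y|-\varepsilon/2$ and $|Y\wedge e'|-|Y||e'|\sin\delta$ are constant on it. Here $Y=(\tilde b_{11},\tilde b_{21})$ is taken from a square containing the edge.

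Edges with $|Y|\le\varepsilon/2$ are called *slow*. They meet no cycle of $\mathcal C$. Since $|Y-X|\le2\sigma$, every other edge is tangential if the second sign is nonpositive, and transverse if it is positive. Call edges of the last kind *sections*. Call all other edges, and all vertices, *obstacles*.

There are $B\le R^2L^{O(1)}$ obstacles. Each is connected and, by Lemma 3.1, meets at most one cycle of $\mathcal C$.

Every cycle of $\mathcal C$ surrounds an obstacle. To see this, follow a path inside the cycle from an equilibrium until $|X|$ first equals $\varepsilon/4$. By (3.2) this path meets $\Gamma$. It does so at a vertex or on a slow edge, and that obstacle is disjoint from the cycle.

**Step 3. Selecting an annulus.** For a square $Q$ and sections $e,\hat e\subset\Gamma_Q$, define a partial function $g$ as follows. Given a parameter $x$ of $e$, consider the pairs $(t,\hat x)$ with $0\le t\le4/\varepsilon$ and $\hat x$ in the closed parameter interval of $\hat e$, such that
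$$|\Psi_Q(e(x),t)-\hat e(\hat x)|\le\eta.\tag{3.3}$$
If there are any, take the lexicographically smallest pair and put $g(x)=\hat x$.

The function $g$ has complexity $L^{O(1)}$. With $K=L^{O(1)}$ and $\Sigma$ from Lemma 2.1, place on $e$ the measure
$$\frac{K\,dx}{\max(\operatorname{dist}(x,\Sigma),\delta)}.\tag{3.4}$$
Its mass is at most $CK^2L$. Let $\nu$ be the sum of these measures over all triples $(Q,e,\hat e)$. Then $\nu(\mathbb R^2)\le R^2L^{O(1)}$.

Nesting makes $\mathcal C$ a forest. Innermost cycles surround distinct obstacles, so there are at most $B$ leaves. The forest therefore splits into at most $2B$ chains, in which each cycle except the innermost has the next one as its only child.

Put $m=\lceil30L\rceil$. Divide each chain into groups of $m+4$ consecutive cycles, discarding the remainder. The groups span at least $|\mathcal C|/(m+4)-2B$ pairwise disjoint closed annuli. An obstacle meeting two of these annuli would meet two cycles, so at most $B$ annuli meet an obstacle.

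Fix a small absolute constant $c_0$. If
$$|\mathcal C|>(m+4)\big(3B+\nu(\mathbb R^2)/c_0\big),\tag{3.5}$$
then one of the annuli, say $A$, meets no obstacle and has $\nu(A)\le c_0$. The right side of (3.5) is at most $R^2L^{O(1)}$. It remains to show that such an annulus cannot exist.

**Step 4. Approximating the return map.** A section meeting $A$ has its endpoints outside $A$ and crosses each boundary cycle at most once. Thus $\Gamma\cap A$ consists of disjoint arcs $S_j\subset e_j$, $1\le j\le n$, joining the two boundary cycles. Number them cyclically in the direction of the flow. Note that $n\le R^2L^{O(1)}\le\varepsilon^{-3}$.

Each component of $A\setminus\Gamma$ lies in a fast face. A fast face contains no closed orbit, so $n\ge2$ and the components are curvilinear rectangles. Orbits enter the $j$th rectangle through $S_j$ and leave through $S_{j+1}$. They cross it in finite time in either time direction. The passage maps $P_j:S_j\to S_{j+1}$ are therefore homeomorphisms with continuous passage times, and $\Pi=P_n\circ\dots\circ P_1$ is the first return map of $S_1$.

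Let $A'\subset A$ be the annulus between the second and the next-to-last cycles of the group. It contains $m$ cycles of $\mathcal C$ in its interior, and its $\delta$-neighborhood lies in $A$. Let $I_j$ be the parameter interval of $S_j\cap A'$, so that $\delta\le|I_j|\le1$. Let $g_j$ be the function associated with $(Q,e_j,e_{j+1})$, where $Q$ contains the $j$th rectangle.

**Lemma 3.3.** *The function $g_j$ is defined on $I_j$, and $|g_j-P_j|\le\varepsilon^{90}$ there.*

*Proof.* Let $z(t)$ be the orbit starting at $e_j(x)$, and let $\tau$ be its passage time. By Lemma 3.2, the pair $(\tau,P_j(x))$ satisfies (3.3). So $g_j(x)$ is defined, with associated time $t\le\tau$. By the same lemma, $p=e_{j+1}(g_j(x))$ is within $2\eta$ of $z(t)\in A'$. In particular $p\in S_{j+1}$, and this arc continues for length $r$ on both sides of $p$.

Choose orthogonal coordinates in which $X(p)$ is horizontal. Within distance $2r$ of $p$, the orbit through $z(t)$ is a graph of slope $O(r/\varepsilon)\ll\delta$. The height of $S_{j+1}$ above this graph is $O(\eta)$ at $p$, and it changes monotonically at rate at least $\delta/4$. Hence the orbit meets $S_{j+1}$ at a point $z(t')$ within arclength $C\eta/\delta$ of $z(t)$.

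It suffices to show that $t'=\tau$. Suppose not. Between these two times the orbit makes a full circuit, so it visits every rectangle. It also stays within $C\eta/\delta$ of the $j$th rectangle, on which $\pm X_i\ge\varepsilon/4$ for a fixed sign and index. Thus $\pm X_i\ge\varepsilon/5$ somewhere in every rectangle. By (3.2), $\pm X_i>0$ on all of $A$. This is impossible, since $A$ contains closed orbits. ∎

**Step 5. Counting fixed points.** Let $\nu_j$ be the mass of $I_j$ for the measure (3.4) belonging to $g_j$, so that $\sum\nu_j\le c_0$. Let $\rho_j$ be the distance from the midpoint of $I_j$ to the corresponding set $\Sigma$. Since $|I_j|\ge\delta$, we have $\nu_j\ge K|I_j|/(\rho_j+|I_j|)$. As $c_0$ is small, this gives
$$K|I_j|/\rho_j\le2\nu_j.$$

Identify each $I_j$ affinely with $[-1,1]$, with $-1$ on the inner boundary of $A'$. In these coordinates $P_j$ fixes $\pm1$, and $|g_j-P_j|\le\varepsilon^{80}$. By Lemma 2.1, $g_j$ is holomorphic on the complex disk $|x|\le20$, and $|g_j''/g_j'|\le\nu_j$ there. The mean value theorem gives a point of $[-1,1]$ where $g_j'=1+O(\varepsilon^{80})$. Integrating, we obtain
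$$|g_j'(x)-1|+|g_j(x)-x|\le C(\nu_j+\varepsilon^{80})\qquad(|x|\le20).$$
For $c_0$ small, the sum of the right sides over $j$ is at most $1/2$. Hence $\tilde\Pi=g_n\circ\dots\circ g_1$ is holomorphic on $|x|\le10$ and real on the real axis, and
$$|\tilde\Pi(x)-x|\le1\quad(|x|\le10),\qquad|\tilde\Pi-\Pi|\le2n\varepsilon^{80}\le\varepsilon^{70}\quad\text{on }[-1,1].$$

Apply Lemma 3.1(3) on both sides of each of the $m$ interior cycles. We obtain $m$ disjoint intervals, at whose endpoints $\Pi(x)-x$ has opposite signs and modulus at least $\varepsilon^{27}$. So $\tilde\Pi(x)-x$ has distinct zeros $x_1,\dots,x_m\in[-1,1]$, and its modulus exceeds $\varepsilon^{28}$ somewhere on $[-1,1]$.

On the other hand, the maximum principle for $(\tilde\Pi(x)-x)/\prod(x-x_i)$ on $|x|\le10$ gives
$$|\tilde\Pi(x)-x|\le(2/9)^m\le\varepsilon^{30}\qquad\text{on }[-1,1].$$
This contradiction proves the theorem. ∎

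*Proof of Corollary 1.3.* Bernstein's growth inequality, applied in each variable, gives $|F|\le C$ within complex distance $1/d$ of $[-1,1]^2$. Apply Theorem 1.2 to $F(z/d)/C$, with $R=d$ and with $\varepsilon/(Cd)$ in place of $\varepsilon$. ∎

## 4. Tail bounds: Proofs of Theorem 1.4 and Corollary 1.5

Let $F_\theta$ be obtained by rotating every vector of $F$ through the angle $\theta$. For $0<\theta<\pi$ this is a rotated family with $\chi=1$.

For $\Lambda\ge10d$, call $F$ *$\Lambda$-regular* if
$$\|F\|_\infty\le\Lambda,\qquad|F^h|\ge\frac1\Lambda\ \text{ on }S^2\cap\{\xi_0=0\},\qquad|F^h|+|\det DF^h|\ge\frac1\Lambda\ \text{ on }S^2.\tag{4.1}$$
Here $D$ is the derivative along the sphere.

**Proposition 4.1.** *Let $F$ be $\Lambda$-regular. For all $\theta\in(0,\pi)$ outside a set of measure $1/\Lambda$, we have $N(F_\theta)\le d^2\log^{O(1)}\Lambda$. If also $\|F\|_K\le\Lambda$, then $d^2$ can be replaced by $d$.*

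We first deduce the theorem and its corollary.

*Proof of Theorem 1.4.* Fields with a nonhyperbolic closed orbit form a $\sigma$-compact set, which is null by Lemma 2.2 and Fubini's theorem. The number of hyperbolic cycles is lower semicontinuous. So $N$ is measurable.

Increasing $\kappa$, we may assume that $t$ is large. Put $F=F_0+G$, $S=e^{10t}$ and $\Lambda=S^{14}$, and let $\|\cdot\|$ be the norm of the ensemble. Since $\mathbb E\|G\|^2=(d+1)(d+2)$, we have $\|F\|\le S$ outside an event of probability $C/S$. When $\|F\|\le S$, Bernstein's inequality shows that $|F^h|$ and $|F^h|+|\det DF^h|$ are $S^3$-Lipschitz on the sphere.

Fix a point of $S^2$ and an orthonormal tangent frame. By isotropy, the two entries of $F^h$ and the four entries of $DF^h$ are independent Gaussians. The former have variance $1$. The latter have variance $d$ in the Kostlan case and $d(d+3)/4$ in the other case. Thus all six densities are bounded by $1$.

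Separating cases according to whether one matrix entry has modulus less than $\sqrt u$, we get $\mathbb P\{|\det DF^h|\le u\}\le C\sqrt u$. So at the fixed point,
$$\mathbb P\{|F^h|+|\det DF^h|\le2/\Lambda\}\le C\Lambda^{-5/2}.$$
If $\|F\|\le S$ and the last condition in (4.1) fails, the inequality in braces holds on a cap of radius $1/(\Lambda S^3)$. By Fubini's theorem and Markov's inequality, this has probability at most $CS^6\Lambda^{-1/2}=C/S$. The same argument on the equator bounds the probability that the middle condition fails by $CS^3/\Lambda$. Hence, with probability at least $1-C/S$, the field $F$ is $\Lambda$-regular and $\|F\|\le\Lambda$.

Let $\mathcal B$ be the set of fields with more limit cycles than the relevant bound in Proposition 4.1. Averaging over $0<\theta<e^{-t}$, we find an angle in this range with
$$\mathbb P\{F_\theta\in\mathcal B\}\le C/S+e^t/\Lambda\le C'/S.$$
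The field $F_\theta$ is a standard Gaussian with mean $(F_0)_\theta$, and $\|(F_0)_\theta-F_0\|\le1$. The density of the law of $F$ with respect to that of $F_\theta$ therefore has second moment at most $e$. By Cauchy–Schwarz,
$$\mathbb P\{F\in\mathcal B\}\le(eC'/S)^{1/2}\le e^{-t}.$$
Since $\log\Lambda=140t$, the theorem follows. ∎

*Proof of Corollary 1.5.* The monomial coefficients of a Kostlan field have variances between $1$ and $3^d$. The uniform measure on the cube is therefore at most $e^{Cd^3}$ times the Kostlan measure. Theorem 1.4(1), with $t+Cd^3$ in place of $t$, gives (1).

For (2), we may assume $F\neq0$. Scale it so that $\|F\|_\infty=10d/\varepsilon$, and apply Theorem 1.4(2) with $F_0=F$ and $t=\log(20d^2/\varepsilon)$. With probability at least $9/10$ we also have $\|G\|_\infty\le10d$. So some realization of $F+G$ has both required properties. ∎

*Proof of Proposition 4.1.* Put $\xi(z)=(1,z)/\sqrt{1+|z|^2}$ and $\hat F=F^h\circ\xi$, which is a positive multiple of $F$. Let $Z$ be the set of equilibria, and define
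$$\rho(z)=\min\{\operatorname{dist}(z,Z),\,1+|z|\},\qquad h=2+|\log\rho|.$$
For a sufficiently large $M=\Lambda^{O(1)}$, the following hold.

- **(a)** $Z$ consists of at most $d^2$ points of $\{|z|\le M\}$, pairwise at least $1/M$ apart, and $|\det D\hat F|\ge1/M$ on $Z$.
- **(b)** The first two derivatives of $\hat F$ are bounded by $M$, and $|\hat F|\ge M^{-1}\min\{1,\operatorname{dist}(z,Z)\}$.
- **(c)** $|\nabla\phi|\le M/\rho$.
- **(d)** $|z\cdot\nabla\phi|\le M/|z|$ for $|z|\ge M^2$. For $z_0\in Z$ and $0<|z-z_0|\le M^{-2}$, we have $|(z-z_0)\cdot\nabla\phi|\le M|z-z_0|$.

Indeed, Bernstein's inequality bounds the first two derivatives of $F^h$ on $S^2$ by $Cd^2\Lambda$. So $|F^h|\ge1/(2\Lambda)$ on a band of width $\Lambda^{-O(1)}$ about the equator. At a point where $|F^h|\le\Lambda^{-C}$, the inverse of $DF^h$ has norm at most $\Lambda^{O(1)}$. The quantitative inverse function theorem then gives a zero within distance $\Lambda^{O(1)}|F^h|$, and no other zero within distance $\Lambda^{-O(1)}$. With Bézout's theorem, this proves (a) and (b).

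Next, $d\phi=\hat F\wedge d\hat F/|\hat F|^2$. After enlarging $M$, (c) and (d) follow from
$$\|D\xi\|\le\frac C{1+|z|},\qquad|D\xi(z)z|\le\frac1{|z|},\qquad D\hat F(z)(z-z_0)=\hat F(z)+O(\Lambda^C|z-z_0|^2).$$
Properties (a)–(d) are unchanged when $F$ is replaced by $F_\theta$.

**Step 1. The exceptional angles.** The weight $\psi=\rho^{-2}h^{-3/2}$ has integral at most $Cd^2$. By Lemma 2.2, outside a set of angles of measure $Cd^2/M$, every closed orbit is hyperbolic and satisfies
$$\int_\gamma\rho^{-2}h^{-3/2}|v|\,ds\le M.\tag{4.2}$$

At an equilibrium with positive determinant, $\operatorname{tr}D\hat F_\theta$ is a sinusoid in $\theta$ of amplitude at least $2\sqrt{\det D\hat F}$. Discarding a further set of measure $Cd^2/\sqrt M$, we may assume that all these traces have modulus at least $1/M$. The total measure discarded is at most $1/\Lambda$.

Fix a remaining angle and a cycle $\gamma$ of $F_\theta$. Reversing time if necessary, assume that $\gamma$ is attracting. Put $V=v/\rho$ and $d\tau=ds/\rho$. By (2.1), (c) and the fact that $\rho$ is $1$-Lipschitz,
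$$\Big|\frac d{d\tau}\log V-\frac1V\Big|\le2M\qquad\text{almost everywhere}.$$
Considering a minimum of $V$, we find $V\ge1/(2M)$. Hence $\log V$ is $4M$-Lipschitz in $\tau$, while $h$ is $1$-Lipschitz.

The tangent of $\gamma$ turns through $2\pi$, so by (c) its $\tau$-length is at least $2\pi/M$. Inequality (4.2) reads $\int_\gamma Vh^{-3/2}d\tau\le M$. Restricting it to an arc of $\tau$-length $1/M$ gives
$$\frac1{2M}\le V\le CM^2h^{3/2}\qquad\text{on }\gamma.\tag{4.3}$$

**Step 2. Locating the cycle.**

**Lemma 4.2.** *The cycle $\gamma$ lies in*
$$\Omega=\{|z|\le e^{M^4},\ \operatorname{dist}(z,Z)\ge M^{-100}\}.$$

*Proof.* For a fixed point $z_0$, put $\mu=(z-z_0)\cdot\mathbf n$ and $U=\mu/v$. Differentiation gives $d\mu/ds=a\mu-(z-z_0)\cdot\nabla\phi$. Together with (2.1), this yields
$$\frac{dU}{d\tau}=-\frac{U+(z-z_0)\cdot\nabla\phi}V.$$
On an arc from $z_1$ to $z_2$ along which $|(z-z_0)\cdot\nabla\phi|\le\beta$, we therefore have
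$$|U(z_2)|\le\beta+|U(z_1)|\exp\Big(-\int\frac{d\tau}V\Big).\tag{4.4}$$
If the bound $\beta$ holds on the whole cycle, going around repeatedly gives $|U|\le\beta$.

*Infinity.* Take $z_0=0$. Let $z_2$ be a farthest point of $\gamma$, and suppose $|z_2|=e^T$ with $T>M^4$. There $|\mu|=|z_2|$, so (4.3) gives
$$|U(z_2)|\ge cM^{-2}T^{-3/2}.\tag{4.5}$$
Within $\tau$-length $T/4$ of $z_2$ we have $|z|\ge e^{T/2}$, $h\le2T$ and $|U|\le CM$. By (d) we may take $\beta=Me^{-T/2}$ there.

If $\gamma$ has $\tau$-length at most $T/4$, then $|U|\le\beta$, contradicting (4.5). Otherwise consider the arc of $\tau$-length $T/4$ ending at $z_2$. On it, (4.2) gives $\int V\,d\tau\le CMT^{3/2}$. By Cauchy–Schwarz,
$$\int\frac{d\tau}V\ge\frac{cT^{1/2}}M\ge cT^{1/4}.$$
Now (4.4) gives $|U(z_2)|\le CMe^{-cT^{1/4}}$, again contradicting (4.5).

*Equilibria.* Lemma 2.3 handles those with positive determinant. Let $z_0$ be a saddle, translated to $0$, and let $A$ be the linear part of $\hat F_\theta$ there. Let $z_2$ be a nearest point of $\gamma$, and suppose $|z_2|=e^{-T}$ with $T>100\log M$. Then (4.5) holds again.

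In the disk $|z|\le e^{-T/2}$ we may take $\beta=Me^{-T/2}$, which is less than half the right side of (4.5). So $\gamma$ is not contained in this disk. Let $z_1$ be its last point of entry before $z_2$. By (4.4), $|U|\ge cM^{-2}T^{-3/2}$ on the whole arc from $z_1$ to $z_2$. Since $|z\wedge\hat F_\theta|=|\hat F|\,|U|\,V|z|$, properties (b) and (4.3) give
$$|z\wedge Az|\ge cM^{-4}T^{-3/2}|z|^2\qquad\text{on this arc}.$$

Let $\lambda_+\ge M^{-2}$ be the positive eigenvalue of $A$, and let $u$ be a linear form of norm $1$ with $u\circ A=\lambda_+u$. The form $z\wedge Az$ vanishes on $\ker u$, so $|z\wedge Az|\le2M|u(z)||z|$. Hence $|u|\ge cM^{-5}T^{-3/2}|z|$ on the arc.

It follows that $\dot u=\lambda_+u+O(M|z|^2)$ has the sign of $u$, so $|u|$ increases along the arc. Consequently
$$e^{-T}\ge|u(z_2)|\ge|u(z_1)|\ge cM^{-5}T^{-3/2}e^{-T/2},$$
which is false. ∎

On $\Omega$ we have $h\le2M^4$, so (4.3) gives $V\le CM^8$. By (2.2), the normal expansion measured in the metric $|dz|/\rho$ satisfies
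$$\frac{\rho(s)}{\rho(s')}J(s,s')=\frac{V(s')}{V(s)}\exp\Big(-\int\frac{d\tau}V\Big)\le M^{10}\exp\big(-M^{-9}(\tau'-\tau)\big).\tag{4.6}$$

**Step 3. Compressing the plane.** The region $\Omega$ is too large for a direct application of Theorem 1.2, so we change coordinates. Put
$$\langle w\rangle=(1+w\cdot w)^{1/2},\qquad\alpha(w)=\exp(-e^{\langle w\rangle}),\qquad z=E(w)=w/\alpha(w).$$
Then $E$ is a diffeomorphism of $\mathbb R^2$, and $E^{-1}(\Omega)\subset\{|w|\le4\log M\}$. Direct computation gives $(DE)^{-1}=\alpha\mathsf B$ and $\xi\circ E=\Xi$, where
$$\mathsf B=I-\frac{ww^{\mathsf T}}{w\cdot w+\langle w\rangle e^{-\langle w\rangle}},\qquad\Xi=\frac{(\alpha,w)}{(\alpha^2+w\cdot w)^{1/2}}.$$
So $X=\mathsf B\,(F_\theta^h\circ\Xi)$ is a positive multiple of the pullback of $F_\theta$.

On $E^{-1}(\Omega)$, the singular values of $\mathsf B$ and the quantity $\alpha\cdot(\rho\circ E)$ lie between $M^{-O(1)}$ and $M^{O(1)}$. Hence $|X|\ge M^{-O(1)}$ there, and $|dw|$ agrees with $|dz|/\rho$ up to a factor $M^{O(1)}$. The same then holds for arclengths and for normal components in the two metrics. By (4.6), every limit cycle of $X$ is $M^{-O(1)}$-hyperbolic.

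It remains to bound $X$ at complex points. In a tube $|\operatorname{Im}w|\le c$, the function $\langle w\rangle$ is holomorphic and within $1$ of $\langle\operatorname{Re}w\rangle$. So $|\alpha|\le1$, and $\langle w\rangle e^{-\langle w\rangle}$ is bounded. The denominator of $\mathsf B$ and the radicand of $\Xi$ are thus $w\cdot w+O(1)$, and both are positive at real points. After decreasing $c$, the maps $\mathsf B$ and $\Xi$ are bounded and holomorphic in the tube. In a smaller tube, Cauchy's estimates give $|\operatorname{Im}\Xi|\le C|\operatorname{Im}w|$.

Since $\Xi\cdot\Xi=1$, we can write $\Xi=e_1\cos(iu)+e_2\sin(iu)$, with $e_1,e_2$ real and orthonormal and $\sinh u=|\operatorname{Im}\Xi|$. On a great circle, $F_\theta^h$ is a trigonometric polynomial of degree at most $d$. Therefore
$$|F_\theta^h(\Xi)|\le\|F\|_\infty e^{d|\operatorname{Im}\Xi|}.$$
Also, by Cauchy–Schwarz and $|\Xi|^2=1+2|\operatorname{Im}\Xi|^2$,
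$$|F_\theta^h(\Xi)|\le\|F\|_K|\Xi|^d\le\|F\|_Ke^{d|\operatorname{Im}\Xi|^2}.$$

Put $D=d$ in general, and $D=\sqrt d$ if $\|F\|_K\le\Lambda$. Then $|X|\le C\Lambda$ for $|\operatorname{Im}w|\le1/(CD)$. Apply Theorem 1.2 to $X(w/(CD))/(C\Lambda)$, with $R=O(D\log\Lambda)$ and $\varepsilon=\Lambda^{-O(1)}$. This gives $N(F_\theta)\le D^2\log^{O(1)}\Lambda$. ∎

## 5. Liénard systems: Proof of Theorem 1.6

*Proof of Theorem 1.6.* Put $\Lambda=e^{3t}$. Outside an event of probability $(d+4)B/\Lambda$, all $|f_j|\le\Lambda$ and $|f_1|,|f_d|\ge1/\Lambda$. Assume these inequalities.

We first bound the size of the cycles. Changing the signs of $y$ and of time replaces $f$ by $-f$, so for this purpose we may suppose $f_d>0$. Then $xf(x)\ge x^2$ for $|x|\ge x_0=4\Lambda^2$.

Let $\bar x$ be the point of $[-x_0,x_0]$ nearest to $x$, and put $W=x^2+y^2-\bar xy\ge(x^2+y^2)/2$. Then
$$\dot W=-2xf(x)+x\bar x-\mathbf 1_{\{|x|<x_0\}}\,y(y-f(x)),$$
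with either value of the indicator allowed for the one-sided derivatives at $|x|=x_0$. This expression is negative outside a box $|x|\le x_0$, $|y|\le\Lambda^{Cd}$. So the maximum of $W$ on a closed orbit is attained in that box. Together with Lemma 2.3, this places all closed orbits in an annulus
$$\Lambda^{-O(1)}\le|z|\le r_0=\Lambda^{O(d)}.$$

Choose $M=\Lambda^{O(d^2)}$ so that $M\ge\pi r_0^2\Lambda$, so that $|F|\le M$ on the complex ball of radius $3r_0$, and so that on the annulus
$$|F|\ge1/M,\qquad|\nabla\phi|\le M,\qquad|dx/ds|\ge1/2\ \text{ wherever }|x|\le1/M.$$
This is possible because the second component of $F$ is $-x$, while the first is close to $y$ when $x$ is small.

Condition on $f_2,\dots,f_d$. With $\lambda=-f_1$, the fields (1.1) form a rotated family with $\chi=x^2/|F|^2$. Apply Lemma 2.2 to the indicator of $\{|z|\le r_0\}$. Outside a further event of probability $B/\Lambda$, every closed orbit is hyperbolic and satisfies $\int_\gamma|v|\,ds\le M$.

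Take such an orbit, and assume after time reversal that it is attracting. Its length is at least $2\pi/M$. Each arc of length $1/M$ contains a point with $|x|\ge1/(4M)$, so $\int\chi\,ds\ge cM^{-5}$ on the arc. By (2.2), $v\ge cM^{-5}$. Since $v'\ge-Mv$, the integral bound gives $v\le CM^2$. Using (2.2) again,
$$J(s,s')\le CM^7\exp\big(-cM^{-6}(s'-s)\big).$$

Thus every limit cycle of $F(r_0z)/M$ is $M^{-O(1)}$-hyperbolic and lies in the unit disk. Theorem 1.2 with $R=1$ gives $N(F)\le(\log M)^{O(1)}\le(dt)^{O(1)}$. The total exceptional probability is at most $(d+5)B/\Lambda\le e^{-t}$. ∎

## 6. Future Directions and Open Problems

### 6.1. Conditions on the multiplier alone

An $\varepsilon$-attracting cycle has bounded transient expansion. This excludes canard cycles that follow a strongly repelling curve for a long time.

**Problem 6.1.** Does Corollary 1.3 hold for all cycles on which $|F|\ge\varepsilon$ and whose multiplier differs from $1$ by at least $\varepsilon$?

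### 6.2. Fluctuations

Theorem 1.4 controls every moment of the count, but says little about its fluctuations around the mean.

**Problem 6.2.** Does the number of limit cycles of a Kostlan field obey a central limit theorem? What is the smallest admissible exponent $\kappa$ in Theorem 1.4?
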